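\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Rem}{Remark}
\def\R{\mathbb R}
\def\CC{\mathcal C}
\def\eps{\varepsilon}
\begin{document}

\begin{center}
{\Large\bf Instance-optimal two-directional inference for\\ high-dimensional normal means}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
How many of $p$ normal means can be certified to be nonzero, and how many to be negligible? We answer both questions with one confidence set for the empirical distribution of the means, valid in finite samples without sparsity, a minimum signal condition or sample splitting. For independent statistics, its confidence limits for every bounded additive functional are optimal \emph{at every fixed mean vector}, up to a power of $\log p$ and of the range of the means. They are locally minimax for every permutation-invariant functional with bounded differences. Under a minimum signal condition, we determine the exact exponent of the minimax counting error at every sparsity. It is the value of a planar obstacle problem. Near the exact recovery boundary, the counting error is the square root of the minimax Hamming error, a rate that no monotone function of the $p$-values attains as a valid lower limit.
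\end{abstract}

\section{Introduction}

A selection procedure divides the parameters of a large model into an inactive and an active set. Liu, Lin, Liu and Zheng (2020) argued that both sets should be checked, the first for overlooked signals and the second for zeros. Their TOSI procedure does so by sample splitting, under a minimum signal condition. Let $\theta=(\theta_1,\dots,\theta_p)$ be the parameters in the set under study, and let $S(\theta)=\#\{j:\theta_j\ne0\}$. Their two null hypotheses are the cases $r=1$ and $r=p$ of
\begin{equation}\label{eq:H}
H_{0,r}:\ S(\theta)<r\qquad\mbox{vs}\qquad H_{1,r}:\ S(\theta)\ge r .
\end{equation}
Unless the signals are strong enough for exact recovery, mistakes in the two sets are unavoidable. The informative question is then how many there are, which concerns the whole family (\ref{eq:H}).

Work on this question falls into two groups. The first uses monotone functions of $p$-values (Genovese and Wasserman, 2004; Meinshausen and Rice, 2006; Goeman and Solari, 2011). The second also uses the normal law of the non-null statistics. Cai, Jin and Low (2007) treated two-point mixtures, and Jin (2008) introduced Fourier estimators. Brennan, Vinayak and Jamieson (2020) inverted a Kolmogorov--Smirnov band and proved optimality for two-point mixtures with small means. Carpentier and Verzelen (2019) found the minimax separation for (\ref{eq:H}) up to constants. For additive functionals in general, Polyanskiy and Wu (2019) characterized worst-case risks over convex classes by a $\chi^2$ modulus.

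Two gaps remain. First, for signals of order $\sqrt{\log p}$, a constant factor in the signal is a power of $p$ in the count, so separation rates do not give the rate of the counting error. Second, worst-case results do not say what can be certified at the vector that generated the data. The usual lower bounds draw the means independently from a prior, and this makes the count itself fluctuate, sometimes by far more than the attainable error. Fixed means lead to permutation mixtures (Han and Niles-Weed, 2024). For means in $[-M,M]$, their $\chi^2$ divergence from the independent approximation can be $e^{cM^2}$ (Liang and Han, 2025), again a power of $p$. We close both gaps in the normal means model.

\textbf{Generality}: One confidence set gives simultaneous limits for all permutation-invariant functionals. It allows unknown correlation with a known bound on the largest eigenvalue.

\textbf{Optimality}: No valid permutation-invariant limit for an additive functional, even one designed for the true $\theta$, improves on ours by more than a polylogarithmic factor, down to errors of polylogarithmic size. The tool is a total variation bound for permutation mixtures that is polynomial in $M$.

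\textbf{Asymptotic theory}: We find the exact minimax exponent for $S(\theta)$ when signals are rare, when zeros are rare, and when neither is. We evaluate it in closed form near exact recovery, and show that monotone procedures lose a power of $p$.

Section~\ref{sec:fw} gives the procedure and Section~\ref{sec:th} its general properties. Section~\ref{sec:count} treats counting, and Section~\ref{sec:dis} discusses limitations. All proofs are in the appendices.

\section{General framework}\label{sec:fw}

We observe $Z\sim N(\theta,\Sigma)$, where $\Sigma$ is a correlation matrix with eigenvalues at most a known $\Lambda$. Let $L=\log p$, $\alpha\in[1/p,1/4]$ and $\tau=\Lambda\log(2p/\alpha)$. For a measure $\nu$ on $\R$ of total mass $p$, put
$$F_\nu(y)=\int\Phi(y-x)\,\nu(dx),\qquad n_\nu(y)=\int\phi(y-x)\,\nu(dx),\qquad W_\nu=1+n_\nu .$$
The subscript $\theta$ refers to $\nu_\theta=\sum_j\delta_{\theta_j}$.

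\begin{description}
\item[Stage I]: With $N(y)=\#\{j:Z_j\le y\}$, form the convex set
$$\CC=\big\{\nu:\ |N(y)-F_\nu(y)|\le 2\sqrt{\tau n_\nu(y)}+4\tau\ \mbox{ for all }y\big\}.$$
\item[Stage II]: Report the range over $\CC$ of each functional of interest. In particular, let
$$\underline S=\inf_{\nu\in\CC}\nu\{x\neq0\},\qquad \overline S_\mu=\sup_{\nu\in\CC}\nu\{|x|\ge\mu\}\quad(\mu>0).$$
\end{description}
If $\CC$ is empty, report $0$. We reject $H_{0,r}$ when $\underline S>r-1$. Thus $p-\underline S$ bounds the number of zeros in an active set, and $\overline S_\mu$ bounds the number of signals of size at least $\mu$ in an inactive set.

\begin{Rem}
Inverting a band is classical (Donoho, 1988; Brennan et al., 2020; Ignatiadis and Wager, 2022), and the standardization resembles higher criticism (Donoho and Jin, 2004). What matters here is that the width depends on the \emph{density} $n_\nu(y)$. When the means are fixed, those far from $y$ add almost nothing to the variance of $N(y)$.
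\end{Rem}

\section{Theoretical properties}\label{sec:th}

The letters $c,C$ denote positive constants that may change from line to line. In this section they are absolute.

\subsection{Conditions and explanation}

Validity needs nothing further. The optimality results use two conditions.
\begin{itemize}
\item[\underline{\bf (A1)}] $\Sigma=I$ and $\Lambda=1$.
\item[\underline{\bf (A2)}] $\theta\in\Theta^p$ for a closed set $\Theta\subset[-M,M]$. We write $\ell=M+5\sqrt L$.
\end{itemize}
The set $\Theta$ may be the whole interval or may encode a minimum signal strength. The number $\ell$ is polylogarithmic in $p$ whenever $M$ is.

{\bf Example 1 (Mean models):} For normal data with known marginal variances, $Z$ is the vector of standardized sample means. There is no restriction on $p$ relative to the sample size.

{\bf Example 2 (Linear regression):} With a full-rank design and normal errors of known variance, $Z$ is the vector of standardized least squares estimates, and $\Lambda$ is computed from the design.

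\subsection{Theoretical results}

We call $\nu$ \emph{$K$-close} to $\theta$ if, everywhere on $\R$,
\begin{equation}\label{eq:close}
|F_\nu-F_\theta|\le K\sqrt{W_\theta}\qquad\mbox{and}\qquad K^{-1}W_\theta\le W_\nu\le KW_\theta .
\end{equation}

\begin{Theorem}\label{th:valid}
For every $\theta\in\R^p$, the event $\mathcal E=\{\nu_\theta\in\CC\}$ has probability at least $1-\alpha$. On $\mathcal E$, every $\nu\in\CC$ is $C\tau L$-close to $\theta$.
\end{Theorem}

For a Borel function $h:\Theta\to[0,1]$, let $\Psi_h(\theta)=\sum_jh(\theta_j)$. Let $\widehat U_h$ be the supremum of $\int h\,d\nu$ over the $\nu\in\CC$ supported in $\Theta$. A competing limit $\widetilde U$ is \emph{valid} if $P_\vartheta\{\widetilde U\ge\Psi_h(\vartheta)\}\ge3/4$ for all $\vartheta\in\Theta^p$.

\begin{Theorem}\label{th:inst}
Assume (A1) and (A2). Suppose that some valid permutation-invariant limit satisfies $P_\theta\{\widetilde U\le\Psi_h(\theta)+d\}\ge3/4$ at the given $\theta$, where $d\ge0$. Then, on $\mathcal E$,
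$$0\le\widehat U_h-\Psi_h(\theta)\le C\ell^{11}(d+1).$$
\end{Theorem}

Lower limits follow by using $1-h$. The competitor may be tailored to both $h$ and $\theta$, while $\CC$ depends on neither. Invariance only prevents it from being told which mean belongs to which coordinate. Without additivity, the procedure remains locally minimax.

\begin{Theorem}\label{th:gen}
Assume (A1) and (A2). Let $\Psi:\R^p\to\R$ be permutation invariant and change by at most $1$ when one coordinate changes. Suppose that some estimator is within $d$ of $\Psi(\vartheta)$, with probability at least $2/3$, for every $\vartheta\in[-\ell,\ell]^p$ with $|F_\vartheta-F_\theta|\le C\ell^{15}\sqrt{W_\theta}$. Then, on $\mathcal E$,
$$|\Psi(\theta')-\Psi(\theta)|\le C\ell^{15}(d+1)\quad\mbox{for all }\theta'\in\Theta^p\mbox{ with }\nu_{\theta'}\in\CC .$$
\end{Theorem}

For example, $\Psi(\theta)$ may be the number of coordinates that must be changed to make an arbitrary permutation-invariant hypothesis true.

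\section{Application to counting zeros and nonzeros}\label{sec:count}

Fix $t>0$ and $a_0,a_1\in(0,1]$ with $\max(a_0,a_1)=1$, and put $a=\min(a_0,a_1)$. Let $\Theta_p$ consist of the vectors with at most $p^{a_0}$ zeros and at most $p^{a_1}$ nonzeros, each nonzero having absolute value at least $\mu=t\sqrt L$. The means need not be bounded. Define
$$e(v)=\max\Big\{a_0-\frac{v^2}2,\ a_1-\frac{(t-|v|)_+^2}2\Big\},\qquad A(x)=-\frac12\min_v\{(x-v)^2+e(v)\},$$
and $H=\min_ve(v)$. If $H<0$, thresholding recovers the support exactly, so we assume $H>0$. For $a_0=1$, the minimax Hamming error of variable selection is $p^{H+o(1)}$ (see Ji and Jin, 2012).

Let $\mathcal U$ be the class of subharmonic functions $u$ on $\mathbb C$ such that
\begin{equation}\label{eq:obst}
u(x+iy)\le \frac{y^2}2+A(x)\ \mbox{ everywhere},\qquad u(x)\le-a_1\ \mbox{ for real }|x|\ge t .
\end{equation}
The value of this obstacle problem is
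$$b=-\sup\{u(x):u\in\mathcal U,\ 0\le x\le t\}.$$
Since $-1/2\le A\le-H/2$ and the constant $-1$ lies in $\mathcal U$, we have $H/2\le b\le1$.

\begin{Theorem}\label{th:exp}
\begin{itemize}
\item[(i)] If $\Lambda=p^{o(1)}$, then uniformly over $\theta\in\Theta_p$, on $\mathcal E$,
$$S(\theta)-p^{b+o(1)}\le\underline S\le S(\theta)\le\overline S_\mu\le S(\theta)+p^{b+o(1)} .$$
\item[(ii)] Under (A1), $\ \inf_{\widehat S}\sup_{\theta\in\Theta_p}E_\theta|\widehat S-S(\theta)|=p^{\min(a,b)+o(1)}$.
\end{itemize}
\end{Theorem}

The error $p^a$ is that of a constant estimator. Whenever a better exponent is possible, $\underline S$ attains it, although it is valid for all $\theta$ and does not use $a_0$, $a_1$ or $t$.

\begin{Theorem}\label{th:expl}
\begin{itemize}
\item[(i)] If $H\le(1-8/\pi^2)a_1$, then $b=H/2$.
\item[(ii)] If $a_0=a_1=1$, then
$$1-t-\frac{t^3}{16}\ \le\ b\ \le\ 1-\int_0^t\big(1-\pi^2x^2/4\big)_+^{1/2}\,dx .$$
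In particular, the proportion of zeros can be estimated with error at most $p^{-1/2+o(1)}$ once $t\ge2/\pi$.
\end{itemize}
\end{Theorem}

Call a lower limit \emph{monotone} if it is a permutation-invariant nondecreasing function of $|Z_1|,\dots,|Z_p|$. This covers closed testing with Simes, Fisher or higher criticism local tests. Put
$$b_{\rm mon}=\min_{0\le y\le t}\max\Big\{\frac12-\frac{y^2}4,\ a_1-\frac{(t-y)^2}2\Big\}.$$

\begin{Theorem}\label{th:mon}
Assume (A1), $a_0=1$ and $0<\gamma<\min(a_1,b_{\rm mon})$. There is $\theta\in\Theta_p$ at which every monotone limit $\widetilde S$ with $\inf_{\vartheta\in\R^p}P_\vartheta\{\widetilde S\le S(\vartheta)\}\ge1-\alpha$ satisfies
$P_\theta\{\widetilde S\le S(\theta)-p^\gamma\}\ge1-\alpha-o(1)$.
\end{Theorem}

In the range of Theorem~\ref{th:expl}(i), $b_{\rm mon}>H/2=b$. For $a_0=a_1=1$ and $t=2/\pi$, monotone limits miss about $p^{0.797}$ signals, whereas $\underline S$ misses at most $p^{1/2+o(1)}$.

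\section{Discussion}\label{sec:dis}

One band for the empirical distribution function yields nearly the best possible limits in both directions, at each mean vector. The result has three limitations. It uses exact normality with known variances, so it does not extend automatically to estimators that are only asymptotically normal. The powers of $\ell$ are large and not optimized. In particular, the band cannot resolve the last few coordinates, and for $r=p$ it should be combined with the test based on $\min_j|Z_j|$. Finally, $b$ is characterized everywhere but given in closed form only in the range of Theorem~\ref{th:expl}(i).

\appendix
\section{Proof of Theorem \ref{th:valid}}

{\bf Part 1.} Let $v(y)=\sum_j\Phi(y-\theta_j)\Phi(\theta_j-y)$. Since $\Phi(-|x|)\le2\phi(x)$, we have $v\le2n_\theta$. The Gaussian H\"older inequality (Chen, Dafnis and Paouris, 2015) states that $E\prod_jf_j(Z_j)\le\prod_j\{Ef_j(Z_j)^\Lambda\}^{1/\Lambda}$ for $f_j\ge0$; Han and Zhang (2026) use it for a related purpose. Hence Chernoff bounds for the independent case hold after being raised to the power $1/\Lambda$. Bernstein's bound gives
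$$P\{|N(y)-F_\theta(y)|>\sqrt{2\tau v(y)}+2\tau/3\}\le2e^{-\tau/\Lambda}=\alpha/p .$$
Apply this at the $p-1$ points where $F_\theta$ is an integer. On each interval that they determine, $F_\theta$ and $v$ vary by at most $1$, and $N$ is monotone. So with probability at least $1-\alpha$, for all $y$,
$$|N-F_\theta|\le1+\sqrt{2\tau(v+1)}+2\tau/3\le2\sqrt{\tau n_\theta}+4\tau .$$

{\bf Part 2.} For any $\nu$ of mass $p$ and $|y-y'|\le L^{-1/2}$, we have $W_\nu(y')\le CW_\nu(y)$. Indeed, $\phi(y'-x)\le C\phi(y-x)$ if $|x-y|\le3\sqrt L$, and $\phi(y'-x)\le1/p$ otherwise. For $\nu,\nu'\in\CC$, comparing the increments of $F_\nu$ and $F_{\nu'}$ over $[y,y+L^{-1/2}]$ therefore gives
$$W_\nu\le CW_{\nu'}+C\sqrt{\tau L}\,\big(\sqrt{W_\nu}+\sqrt{W_{\nu'}}\big)+C\tau\sqrt L .$$
Thus $W_\nu\le C(W_{\nu'}+\tau L)$. Together with the definition of $\CC$, this yields (\ref{eq:close}). \hfill$\Box$

\section{Proofs of Theorems \ref{th:inst} and \ref{th:gen}}

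\subsection{A bound for permutation mixtures}

Consider finite signed measures on the space of finite multisets of reals. Define the product $PQ$ as the image of $P\otimes Q$ under union. It is commutative, and the total variation norm satisfies $\|PQ\|\le\|P\|\|Q\|$, as in the operator method of Le Cam (1960). An integrable function on $\R$ is viewed as a measure on singletons. Under (A1), the unordered sample has law $Q_\theta=\prod_j\phi(\cdot-\theta_j)$.

For integers $|i|\le\ell^2$, let $y_i=i/\ell$ and $I_i=[y_i-1/\ell,y_i+1/\ell]$. Let $r_i$ be the uniform density on $I_i$, with distribution function $R_i$. Let $\chi_i(y)=(1-\ell|y-y_i|)_+$ and $\chi_\infty=1-\sum_i\chi_i$, so that $\chi_\infty=0$ on $[1-\ell,\ell-1]$. For a Lipschitz function $U$, write $[U]_i=\sup_{I_i}(\ell|U|+|U'|)$.

\begin{Lem}\label{lem:smooth}
If $\zeta$ is any finite vector with entries in $[-\ell,\ell]$, then
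$\|(\chi_iU)'Q_\zeta\|\le C[U]_i/\sqrt{W_\zeta(y_i)}$.
\end{Lem}

{\bf Proof.} The function $u=(\chi_iU)'$ is supported in $I_i$, has integral zero, and is bounded by $[U]_i$. Each factor of $Q_\zeta$ dominates $c\ell^{-1}\phi(y_i-\zeta_j)r_i$. So $Q_\zeta$ is a mixture of laws that contain $k$ independent points from $r_i$, where $k$ is a sum of independent Bernoulli variables with mean $\lambda=cn_\zeta(y_i)/\ell$. For independent $X_j\sim r_i$,
$$\|ur_i^k\|=E\Big|\frac1{k+1}\sum_{j=0}^k\frac{u(X_j)}{r_i(X_j)}\Big|\le\frac{2[U]_i}{\ell\sqrt{k+1}} .$$
Finally, $E(k+1)^{-1}=\int_0^1Ex^k\,dx\le\min(1,1/\lambda)\le C\ell/W_\zeta(y_i)$. \hfill$\Box$

\medskip
For $j$ in a set $J$ of size at most $p$, let $G_j^0,G_j^1$ be distribution functions of mixtures of $N(x,1)$ with $|x|\le M$. Put
$$U_j=G_j^1-G_j^0,\qquad G_j^q=G_j^0+qU_j,\qquad f_j^q=(G_j^q)',\qquad s_j=\min(G_j^{1/2},1-G_j^{1/2}).$$

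\begin{Lem}\label{lem:path}
Let $B_1,B_2$ be laws of the form $Q_\zeta$ in Lemma~\ref{lem:smooth}, both with $W_\zeta(y_i)\ge cV_i$, where $V_i\ge1$. Suppose that $[\sum_JU_j]_i\le\beta_1\sqrt{V_i}$ and $\sum_Js_j(y_i)\le\beta_2V_i$ for all $i$. Then, for $0\le q\le1$,
$$\Big\|\frac d{dq}\,B_1B_2\prod_{j\in J}f_j^q\Big\|\le C(\beta_1\ell^2+\beta_2\ell^6+\ell^3p^{-3}).$$
\end{Lem}

{\bf Proof.} On $[-\ell-1,\ell+1]$, each such mixture satisfies $G'\le C\ell\min(G,1-G)$. Hence, with $s_{ji}=s_j(y_i)$, we have $[U_j]_i\le C\ell s_{ji}$, and $s_{ji}$ changes by a bounded factor when $i$ changes by one.

Drop the superscript $q$. Let $\Pi_{-j}$ and $\Pi_{-j,-k}$ be the product of the $f$'s with the indicated factors omitted. The derivative equals $\sum_jU_j'\Pi_{-j}B_1B_2$. Write $U_j'=\sum_iu_{ji}+(\chi_\infty U_j)'$ with $u_{ji}=(\chi_iU_j)'$. The last term has norm at most $Cp^{-8}$.

Fix $i$, and draw $k\in J$ with probability proportional to $s_{ki}$. For $j\ne k$,
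$$\Pi_{-j}=\Pi_{-k}+(f_k-f_j)\Pi_{-j,-k}.$$
This identity gives all the $u_{ji}$ a common factor, so that they can cancel. By it and Lemma~\ref{lem:smooth},
\begin{align}
\Big\|\sum_ju_{ji}\Pi_{-j}B_1B_2\Big\|&\le\Big\|\sum_ju_{ji}B_1\Big\|+E_k\sum_j\|u_{ji}B_1\|\,\|(f_k-f_j)B_2\|\nonumber\\
&\le C\beta_1+\frac{C\ell}{\sqrt{V_i}}\sum_js_{ji}\|(f_j-r_i)B_2\| .\label{eq:transfer}
\end{align}
The second line uses the triangle inequality through $r_i$ and the law of $k$.

We claim that, for every window index $m$,
\begin{equation}\label{eq:min}
s_{ji}\,[G_j-R_i]_m\le C\ell\min(s_{ji},s_{jm}).
\end{equation}
The bracket is always at most $C\ell$, which gives the bound by $s_{ji}$ and settles $|m-i|\le1$. If $m\le i-2$, the bracket is at most $C\ell G_j^{1/2}(y_m)$, while $s_{ji}\le1-G_j^{1/2}(y_m)$. Their product is at most $C\ell s_{jm}$. The case $m\ge i+2$ is symmetric. Also, $s_{ji}\|\{\chi_\infty(G_j-R_i)\}'\|\le Cp^{-4}$. Indeed, the norm is at most $Cp^{-8}$ if $|y_i|\le\ell-2$; otherwise it is bounded and $s_{ji}\le p^{-4}$.

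Decompose $f_j-r_i$ over the windows and apply Lemma~\ref{lem:smooth} and (\ref{eq:min}). The last term of (\ref{eq:transfer}) is at most
$$C\ell^2\sum_m\frac{\beta_2\min(V_i,V_m)}{\sqrt{V_iV_m}}+C\ell p^{-3}\le C\beta_2\ell^4+C\ell p^{-3}.$$
Summing over the $O(\ell^2)$ values of $i$ completes the proof. \hfill$\Box$

\medskip
Now let $\nu$ be supported in $\Theta$ and $K$-close to $\theta$. Sort $\theta$ increasingly. Write $\nu=\sum_j\nu_j$, where $\nu_j$ is the image of Lebesgue measure on $(j-1,j)$ under the quantile function of $\nu$. Take $G_j^0=\Phi(\cdot-\theta_j)$ and $G_j^1=F_{\nu_j}$, and put $W_i=W_\theta(y_i)$.

\begin{Lem}\label{lem:quant}
If $J\subset\{1,\dots,p\}$ is a residue class modulo $m$, then
$$\Big[\sum_JU_j\Big]_i\le\frac{CK\ell^5\sqrt{W_i}}m+C\ell,\qquad\sum_Js_j(y_i)\le\frac{CKW_i}m+C,\qquad\sum_J\phi(y-\theta_j)\ge\frac{n_\theta(y)}m-1 .$$
\end{Lem}

{\bf Proof.} The sum of a finite sequence over a residue class differs from $1/m$ times the full sum by at most the total variation of the sequence, extended by zeros. By the ordering, the sequences $G_j^0(y)$, $G_j^1(y)$, $s_j(y)$ have variation at most $2$, and $f_j^0(y)$, $f_j^1(y)$ have variation at most $1$. So it suffices to prove the first two bounds for $m=1$.

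The function $F_\nu-F_\theta=\sum_jU_j$ is entire and bounded by $Cp$ on the unit disc about $y_i$. On $I_i$, a Taylor polynomial of degree $CL$ approximates it and its derivative within $1$. Markov's inequality for polynomials then bounds its derivative on $I_i$ by $CL^2\ell K\sqrt{W_i}$. This proves the first bound.

For the second, let $k=\#\{j:\theta_j\le y\}$ and $k'=\nu(-\infty,y]$. Bound $s_j$ by $1-G_j^{1/2}$ for $j\le k$ and by $G_j^{1/2}$ for $j>k$. This gives
$$2\sum_js_j(y)\le\int\Phi(-|y-x|)\,(\nu_\theta+\nu)(dx)+|k-k'| .$$
The integral is at most $2n_\theta+2n_\nu$, and $|k-k'|\le|F_\nu-F_\theta|+2n_\theta+2n_\nu$. Now use (\ref{eq:close}). \hfill$\Box$

\begin{Pro}\label{pro:two}
Let $\nu$ be as above, and suppose that $\Delta=\int h\,d\nu-\Psi_h(\theta)\ge CK\ell^7$. There is a random vector $\theta'\in\Theta^p$ such that
$$\|EQ_{\theta'}-Q_\theta\|\le0.01\qquad\mbox{and}\qquad P\Big\{\Psi_h(\theta')-\Psi_h(\theta)\ge\frac\Delta{CK\ell^7}\Big\}\ge0.4 .$$
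It is obtained by replacing each $\theta_j$ independently, with probability at most $0.01$, by a draw from $\nu_j$.
\end{Pro}

{\bf Proof.} Choose a class $J$ modulo $3$ with $\sum_J\{\int h\,d\nu_j-h(\theta_j)\}\ge\Delta/3$. Replace its coordinates with probability $q=c/(K\ell^7)$. Let the other two classes supply $B_1$ and $B_2$. By Lemma~\ref{lem:quant}, Lemma~\ref{lem:path} applies with $V_i=W_i$, $\beta_1=CK\ell^5$ and $\beta_2=CK$. Integration over $[0,q]$ gives the first claim.

The variable $X=\Psi_h(\theta')-\Psi_h(\theta)$ is a sum of independent terms in $[-1,1]$, and $EX\ge q\Delta/3$ exceeds a large constant. If ${\rm var}(X)\le(EX)^2/8$, Chebyshev's inequality gives $P(X\ge EX/2)\ge1/2$. Otherwise, the Berry--Esseen theorem gives $P(X\ge EX)\ge0.4$. \hfill$\Box$

\subsection{Completion of the proofs}

On $\mathcal E$, every member of $\CC$ is $K$-close to $\theta$ with $K=C\ell^4$.

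\medskip
\noindent{\bf Proof of Theorem \ref{th:inst}.} If the upper bound fails, some $\nu$ has $\Delta>CK\ell^7(d+1)$. Take $\theta'$ from Proposition~\ref{pro:two}. By validity, $\widetilde U>\Psi_h(\theta)+d$ has probability at least $0.4\times3/4$ under $EQ_{\theta'}$. It therefore has probability at least $0.29$ under $Q_\theta$, a contradiction. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{th:gen}.} We may assume $p\ge C\ell^{15}$, since $|\Psi(\theta')-\Psi(\theta)|\le p$. Sort both vectors. We join them by a chain of $O(\ell^{15})$ steps, each of which either changes one coordinate or changes $Q$ by at most $0.1$.

Let $w=\lceil C_1\ell^6\rceil$. First change the leading $k\le6\ell w$ coordinates, one at a time, so as to put $2w$ of them at each integer in $[-\ell,\ell]$. Next let $m=3\lceil C_2\ell^{15}\rceil$. Switch the remaining coordinates from $\theta_j$ to $\theta_j'$, one class modulo $m$ at a time, finishing each class modulo $3$ before starting the next. Finally, change the leading $k$ coordinates to those of $\theta'$.

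In a middle step, form each of $B_1,B_2$ from one of the other two classes modulo $3$, together with $w$ of the points at each integer. Such a class consists wholly of $\theta_j$'s or wholly of $\theta_j'$'s. Thus
$$W_\zeta(y_i)\ge\{W_i/(3K)-2-k\}_++cw\ge cV_i,\qquad V_i=W_i/(K\ell)+w .$$
The class being switched has lost at most one index to the leading block. Lemma~\ref{lem:quant} therefore gives
$$\beta_1\le C\ell^5K\sqrt{K\ell}/m+C\ell/\sqrt w,\qquad\beta_2\le CK^2\ell/m+C/w .$$
For large $C_1$ and then large $C_2$, Lemma~\ref{lem:path} bounds the change in $Q$ by $0.1$.

Every $\vartheta$ in the chain has $|F_\vartheta-F_\theta|\le K\sqrt{W_\theta}+Cm$, so the assumed estimator is accurate there. After a random permutation of the data, it depends only on the unordered sample. In a middle step, its two accuracy events must intersect, so $\Psi$ changes by at most $2d$. Each other step changes $\Psi$ by at most $1$. \hfill$\Box$

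\section{Proof of Theorem \ref{th:exp}}

From here on, constants may depend on $a_0,a_1,t$. The use of convex duality followed by complex analysis comes from Moitra and Saks (2013) and Polyanskiy and Wu (2019). Standard potential theory is taken from Ransford (1995). We also need the one-variable case of the theorem of Ohsawa and Takegoshi (1987): if $\varphi$ is subharmonic on $\mathbb C$ and $\varphi(x_0)>-\infty$, there is an entire function $\psi$ with $\psi(x_0)=1$ and
\begin{equation}\label{eq:OT}
\int_{\mathbb C}|\psi(z)|^2e^{-\varphi(z)}(1+|z-x_0|^2)^{-2}\,dx\,dy\le Ce^{-\varphi(x_0)},
\end{equation}
where $C$ is absolute.

\medskip
{\bf Part 1.} We construct a smooth substitute for $1\{x\ne0\}$. Fix a small $\eps>0$. Choose $u\in\mathcal U$ and $x_0\in[0,t]$ with $u(x_0)\ge-b-\eps$. Apply (\ref{eq:OT}) with $\varphi=(1-\eps)Lu$, and set
$$k(z)=\psi(z)\overline{\psi(\bar z)}\,e^{-2(z-x_0)^2}.$$
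Then $k$ is entire, $k\ge0$ on $\R$, and $k(x_0)=1$.

Bound $|\psi(z)|^2$ by its mean over a disc of small radius $\eta=\eta(\eps)$. Since $A$ is Lipschitz, $u\le(|y|+\eta)^2/2+A(x)+C\eta$ on the disc about $x+iy$. If $y=0$ and $|x|\ge t$, then $u\le-a_1+\eps$ on it. This follows, uniformly in $x$, from the two-constants theorem in a unit disc slit along a radius. Hence, for large $p$,
\begin{align}
|zk(z)|&\le p^{\,b+C\eps+A(x)+(1-\eps/4)y^2/2}\,e^{-x^2}&&(z=x+iy),\label{eq:k1}\\
|xk(x)|&\le p^{\,b-a_1+C\eps}\,e^{-x^2}&&(x\mbox{ real},\ |x|\ge t).\label{eq:k2}
\end{align}
As in Lemma~\ref{lem:quant}, Taylor approximation and Markov's inequality give $\max_{[0,t]}|k'|\le CL^2\max_{[0,t]}k$. So $k\ge1/2$ on a subinterval of $[0,t]$ of length $c/L^2$, and $I=\int_0^tx\{k(x)+k(-x)\}dx\ge c/L^4$. Define
$$g(X)=\frac1I\int_0^{X/\sqrt L}x\{k(x)+k(-x)\}\,dx .$$
This function is even and nondecreasing on $[0,\infty)$. By (\ref{eq:k2}),
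\begin{equation}\label{eq:g}
g(0)=0,\qquad g(\mu)=1,\qquad g(\infty)\le1+p^{\,b-a_1+C\eps}.
\end{equation}

{\bf Part 2.} We show that $\CC$ determines $\int g\,d\nu$ accurately. Put
$$f(Y)=\frac1{\sqrt{2\pi}}\int_\R g'(X+iV)\,e^{(X+iV-Y)^2/2}\,dV .$$
By (\ref{eq:k1}) and Cauchy's theorem, this does not depend on $X\in\R$. Taking $X=Y$ shows that the Fourier transform of $f$ is $e^{\omega^2/2}$ times that of $g'$. Thus $g'=\phi*f$.

The function $e(v)+v^2$ is a maximum of convex quadratics, and $e$ is Lipschitz. So for each $v$ there is an $x$, with $|x-v|\le C$, at which the minimum defining $A(x)$ is attained by $v$. That is, $A(x)+(x-v)^2/2=-e(v)/2$. Taking $X=x\sqrt L$ and using (\ref{eq:k1}),
$$|f(v\sqrt L)|\le p^{\,b+C\eps-e(v)/2}e^{-v^2/2}.$$
For $\theta\in\Theta_p$ we have $W_\theta(v\sqrt L)\le3p^{e(v)}$. By Theorem~\ref{th:valid}, on $\mathcal E$ every $\nu\in\CC$ satisfies
$$\Big|\int g\,d(\nu-\nu_\theta)\Big|=\Big|\int f\,(F_\nu-F_\theta)\Big|\le p^{\,b+C\eps}.$$
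By (\ref{eq:g}), $\nu\{|x|\ge\mu\}\le\int g\,d\nu\le g(\infty)\,\nu\{x\ne0\}$, and likewise for $\nu_\theta$. Since $S(\theta)\le p^{a_1}$, (i) follows. Taking $\alpha=1/p$, and comparing with the constant estimators $0$ and $p$, gives the upper bound in (ii).

\medskip
{\bf Part 3.} We construct a perturbation for the lower bound. Choose integers $p_0+p_1=p$ with $p_i\ge p^{a_i}/3$, and with $p_i\le p^{a_i}/2$ whenever $a_i<1$. Let $T=\{x:\mu\le|x|\le L\}$ and $\nu_*=p_0\delta_0+(p_1/2)\,{\rm Unif}(T)$. Put $w=\sqrt{W_{\nu_*}}$. Then $w\ge1$, and $w(v\sqrt L)\ge p^{e(v)/2-o(1)}$ locally uniformly in $v$. For $\rho\in L^1(T)$, let
$$J_\rho(Y)=\int_T\{\Phi(Y-x)-\Phi(Y)\}\rho(x)\,dx,\qquad D=\sup\Big\{\int\rho:\ \|\rho\|_1\le\frac{p_1}4,\ |J_\rho|\le w\Big\}.$$
We claim that $D\ge p^{\min(a,b)-o(1)}$.

Apply the Hahn--Banach theorem to the subspace $\{(\rho,J_\rho/w)\}$ of $L^1(T)\times C_0(\R)$. It gives a signed measure $\lambda$ for which the entire function $g_*(z)=\int\{\Phi(Y-z)-\Phi(Y)\}\lambda(dY)$ satisfies
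$$\frac{p_1}4\sup_T|1-g_*|+\int w\,d|\lambda|\le D .$$
Suppose that $D\le p^\gamma$ along a subsequence, with $\gamma<\min(a,b)$. Consider the subharmonic functions
$$u_p(z)=L^{-1}\log\{|g_*(z\sqrt L+1)-g_*(z\sqrt L)|/D\}.$$
They have three properties.
\begin{itemize}
\item Since $|g_*'(X+iV)|\le De^{V^2/2}\sup_Ye^{-(X-Y)^2/2}/w(Y)$, we have $u_p\le y^2/2+A(x)+o(1)$ locally uniformly.
\item Since $|1-g_*|\le4D/p_1$ on $T$, we have $\limsup u_p(x)\le-a_1$ for real $|x|>t$.
\item Since $g_*(0)=0$ and $g_*(\lceil\mu\rceil)\ge1/2$ for large $p$, telescoping gives $\max_{[0,t]}u_p\ge-\gamma-o(1)$.
\end{itemize}
Let $u$ be the upper semicontinuous regularization of $\limsup u_p$. Hartogs' lemma gives $\max_{[0,t]}u\ge-\gamma$. By the Brelot--Cartan theorem, $u$ is subharmonic and equals $\limsup u_p$ off a polar set. A segment with a polar set removed is non-thin at each point of the closed segment. So $u(x)\le-a_1$ for all real $|x|\ge t$. Hence $u\in\mathcal U$ and $b\le\gamma$, a contradiction. This proves the claim.

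\medskip
{\bf Part 4.} Take a feasible $\rho$ with $\int\rho=\Delta=\min(D/2,p^a/100)$. Add $2|\rho|\,dx$ and a multiple of ${\rm Unif}(T)$ to $\nu_*$ to obtain a measure $\nu_0$ of mass $p$. Let $\nu=\nu_0+\rho\,dx-\Delta\delta_0$. Then $\nu_0/2\le\nu\le2\nu_0$ and $|F_\nu-F_{\nu_0}|\le w$.

Let $\theta\in\Theta_p$ consist of $p_0$ zeros and $p_1$ equally spaced quantiles of the restriction of $\nu_0$ to $T$. Then $|F_\theta-F_{\nu_0}|\le1$ and $|n_\theta-n_{\nu_0}|\le1$. So $\nu$ is $C$-close to $\theta$. Apply Proposition~\ref{pro:two} with $\Theta=\{0\}\cup T$ and $h=1\{x\ne0\}$. With probability at least $0.4$,
$$S(\theta')\ge S(\theta)+\delta,\qquad\mbox{where }\delta=c\Delta/L^7 .$$
The numbers of zeros ($i=0$) and nonzeros ($i=1$) of $\theta'$ are sums of independent Bernoulli variables, with mean at most $0.6p^{a_i}$ when $a_i<1$. Thus $P(\theta'\in\Theta_p)\to1$.

Since $\Theta_p$ is permutation invariant, we may assume that an estimator depends only on the unordered sample and independent randomness. Suppose that $\widehat S<S(\theta)+\delta/2$ with probability at least $0.8$ under $\theta$. Then, with probability at least $0.19-o(1)$, we have both $\theta'\in\Theta_p$ and an error of at least $\delta/2$ at $\theta'$. In either case the maximal risk is at least $c\delta$, which proves (ii). \hfill$\Box$

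\section{Proofs of Theorems \ref{th:expl} and \ref{th:mon}}

The next construction uses the classical hodograph method for seepage problems (Polubarinova-Kochina, 1962).

\begin{Lem}\label{lem:hodo}
For $0<t\le2/\pi$, there is a continuous subharmonic function $u_t\le(y^2-1)/2$ such that $u_t(x)=-1$ for real $|x|\ge t$, and
$$u_t(0)=-1+\int_0^t(1-\pi^2x^2/4)^{1/2}dx .$$
For $t=2/\pi$, it equals $(y^2-1)/2$ at the origin and near every other point of the imaginary axis.
\end{Lem}

{\bf Proof.} Let $\sigma=\pi t/2$ and $\kappa=\sqrt{1-\sigma^2}$. For $\omega$ in the fourth quadrant, take $R=\sqrt{\omega^2-\kappa^2}$ in the same quadrant, and set
$$z(\omega)=\frac\omega\pi\log\frac{R+\sigma}{R-\sigma}$$
with the principal logarithm. Its boundary values are as follows.
\begin{itemize}
\item On $(0,\kappa)$, $z=(2i\omega/\pi)\arctan(\sigma/|R|)$ rises from $0$ to $i\kappa$.
\item On $(\kappa,1)$, ${\rm Im}\,z=\omega$, and ${\rm Re}\,z$ increases from $0$ to $\infty$. Call this curve $\Gamma$.
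\item On $(1,\infty)$, $z$ is real and decreases from $\infty$ to $t$.
\item On the negative imaginary axis, $z=(2|\omega|/\pi)\arctan(\sigma/|R|)$ increases with $|\omega|$ from $0$ to $t$.
\end{itemize}
By the argument principle, $z$ maps the quadrant conformally onto the part $\Omega$ of the first quadrant below $\Gamma$. Define a harmonic function $u$ on $\Omega$ by $u_y+iu_x=\omega(z)$. On $\Gamma$ its gradient is $(0,y)$. With a suitable additive constant, it therefore extends as a $C^1$ function equal to $(y^2-1)/2$ above $\Gamma$.

Extend $u$ evenly in $x$ and $y$. Its normal derivative vanishes on the imaginary axis and on $(0,t)$, while $u_y>0$ just above $(t,\infty)$. So $u$ is subharmonic, the finitely many corner points being removable. On $(t,\infty)$ we have $u_x=0$. As $x\to\infty$, $\Gamma$ tends to height $1$ and $u_y\to1$ below it. Hence $u=-1$ on this ray.

The harmonic function ${\rm Im}\,z-{\rm Re}\,\omega=y-u_y$ is bounded above and nonpositive on the boundary. Thus $(y^2-1)/2-u$ decreases along vertical lines until it vanishes on $\Gamma$, and so it is nonnegative. Finally, integration by parts along the imaginary axis gives
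$$u(0)=-\frac{1+\kappa^2}2+\frac2\pi\int_0^\kappa v\arctan\frac\sigma v\,dv=-1+\frac{\arcsin\sigma+\sigma\kappa}\pi,$$
which is the stated value. The last assertion holds because $\kappa=0$ when $t=2/\pi$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{th:expl}.} (i) Let $y_*\in[0,t)$ minimize $e$. Then $H=a_1-(t-y_*)^2/2$ and $A(y_*)=-H/2$. For $x\ge(t+y_*)/2$, direct minimization gives $A(x)=\{(t-x)_+^2-a_1\}/2$. The obstacle $y^2/2+A(x)$ is subharmonic everywhere, because $A(x)+x^2/2$ is convex. Its Laplacian is at least $1$ where $|x|>(t+y_*)/2$.

Let $v_0=(y^2-1)/2-u_{2/\pi}$ for $x\ge0$, and $v_0=0$ for $x<0$. Then $v_0\ge0$, its Laplacian is at most $1$, and $v_0=1/2$ on $[2/\pi,\infty)$. Put
$$v(z)=a_1v_0\big((z-t)/\sqrt{a_1}+2/\pi\big).$$
It vanishes for $x\le t-(2/\pi)\sqrt{a_1}$. The hypothesis says exactly that this point is at least $(t+y_*)/2$. Hence $u=y^2/2+A(x)-v(z)-v(-z)$ is subharmonic, and it equals $-a_1$ for real $|x|\ge t$. So $u\in\mathcal U$ and $u(y_*)=-H/2$, which gives $b\le H/2$.

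(ii) Since $A\ge-1/2$, the function $u_{\min(t,2/\pi)}$ lies in $\mathcal U$. This gives the upper bound. For the lower bound, note that $H=1-t^2/8$, so every $u\in\mathcal U$ is at most $t^2/16$ on the strip $|y|\le1$. The function $-1+(1+t^2/16)\,{\rm Re}\sqrt{t^2-z^2}$ is harmonic off the two rays. As ${\rm Re}\sqrt{t^2-z^2}\ge|y|$, it dominates $u$ on the boundary of the slit strip. By the maximum principle for functions bounded above, $u\le-1+t+t^3/16$ on $[0,t]$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{th:mon}.} Let $\theta$ have $s=\lfloor p^{a_1}/2\rfloor$ entries equal to $\mu$ and the rest zero. Fix $\gamma'$ with $\gamma<\gamma'<\min(a_1,b_{\rm mon})$. We first show that, up to $o(1)$ in total variation of the unordered absolute values, at least $p^\gamma$ of the signal observations may be treated as null observations.

Suppose that $a_1-t^2/2\ge\gamma'$. The density of $|N(\mu,1)|$ dominates $p^{-t^2/2}$ times that of $|N(0,1)|$, and the claim follows at once. This is the impurity of Genovese and Wasserman (2004).

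Otherwise, let $y\in(0,t)$ solve $a_1-(t-y)^2/2=\gamma'$. Then $1/2-y^2/4>\gamma'$. Take $M=\mu$, and let $y_i$ be the grid point nearest $y\sqrt L$. The density of $N(\mu,1)$ dominates $c\ell^{-1}p^{\gamma'-a_1}r_i$. With probability tending to one, between $p^\gamma$ and $p^{\gamma'}$ signals are drawn from this component. Let $B$ be the law of the null observations. Apply Lemma~\ref{lem:smooth} to $U=R_i-\Phi$, using $[U]_m\le C\ell$ for $0\le m\le i+1$ and $[U]_m\le C\ell\phi(y_m)$ otherwise. This gives
$$\|(r_i-\phi)B\|\le C\ell^3\{p\phi(y_i)\}^{-1/2}=o(p^{-\gamma'}).$$
So these draws can be replaced one at a time by $N(0,1)$ draws, at total cost $o(1)$.

Condition on which draws were replaced. With probability $1-o(1)$, the remaining signal observations are dominated in absolute value by normal variables with sufficiently large means. The resulting mean vector has at most $s-p^\gamma$ nonzeros. Monotonicity and validity at that vector complete the proof. \hfill$\Box$

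\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Brennan, J., Vinayak, R. K. and Jamieson, K. (2020). Estimating the number and effect sizes of non-null hypotheses. \emph{ICML}. arXiv:2002.07297.

Cai, T. T., Jin, J. and Low, M. G. (2007). Estimation and confidence sets for sparse normal mixtures. \emph{Ann. Statist.} 35.

Carpentier, A. and Verzelen, N. (2019). Adaptive estimation of the sparsity in the Gaussian vector model. \emph{Ann. Statist.} 47.

Chen, W.-K., Dafnis, N. and Paouris, G. (2015). Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. \emph{Adv. Math.} 280.

Donoho, D. (1988). One-sided inference about functionals of a density. \emph{Ann. Statist.} 16.

Donoho, D. and Jin, J. (2004). Higher criticism for detecting sparse heterogeneous mixtures. \emph{Ann. Statist.} 32.

Genovese, C. and Wasserman, L. (2004). A stochastic process approach to false discovery control. \emph{Ann. Statist.} 32.

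Goeman, J. J. and Solari, A. (2011). Multiple testing for exploratory research. \emph{Statist. Sci.} 26.

Han, Q. and Zhang, C.-H. (2026). Empirical Bayes for correlated Gaussian sequence model. arXiv:2607.03596.

Han, Y. and Niles-Weed, J. (2024). Approximate independence of permutation mixtures. arXiv:2408.09341.

Ignatiadis, N. and Wager, S. (2022). Confidence intervals for nonparametric empirical Bayes analysis. \emph{J. Amer. Statist. Assoc.} 117.

Ji, P. and Jin, J. (2012). UPS delivers optimal phase diagram in high-dimensional variable selection. \emph{Ann. Statist.} 40.

Jin, J. (2008). Proportion of non-zero normal means: universal oracle equivalences and uniformly consistent estimators. \emph{J. R. Stat. Soc. B} 70.

Le Cam, L. (1960). An approximation theorem for the Poisson binomial distribution. \emph{Pacific J. Math.} 10.

Liang, Y. and Han, Y. (2025). Sharp mean-field analysis of permutation mixtures and permutation-invariant decisions. arXiv:2509.12584.

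Liu, W., Lin, H., Liu, J. and Zheng, S. (2020). Two-directional simultaneous inference for high-dimensional models. arXiv:2012.11100.

Meinshausen, N. and Rice, J. (2006). Estimating the proportion of false null hypotheses among a large number of independently tested hypotheses. \emph{Ann. Statist.} 34.

Moitra, A. and Saks, M. (2013). A polynomial time algorithm for lossy population recovery. \emph{FOCS}.

Ohsawa, T. and Takegoshi, K. (1987). On the extension of $L^2$ holomorphic functions. \emph{Math. Z.} 195.

Polubarinova-Kochina, P. Ya. (1962). \emph{Theory of Ground Water Movement}. Princeton University Press.

Polyanskiy, Y. and Wu, Y. (2019). Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens. arXiv:1902.05616.

Ransford, T. (1995). \emph{Potential Theory in the Complex Plane}. Cambridge University Press.
\par}

\end{document}
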